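\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\HT}{HT}

\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\Ql}{\overline{\bQ}_{\ell}}
\newcommand{\sD}{\mathcal D}
\newcommand{\sL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Effective twists of automorphic Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11F80, 14C30; Secondary 11G18, 14K22}

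\begin{abstract}
We prove the effective form of the Fontaine--Mazur conjecture for regular algebraic, polarizable cusp forms on $GL_n$, when $n$ is odd or the form is square integrable at a finite place. Every twist of the associated Galois representation which has weight $w$ and nonnegative Hodge--Tate weights is found in $H^w$ of a smooth projective variety of dimension $w$. The same holds for tensor products, and, with no condition on $n$ or on the finite places, for tensor squares. It follows that the Tate conjecture implies the general Hodge conjecture for regular motives of odd rank over $\bQ$ with an absolutely irreducible $\ell$-adic realization.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be an $\ell$-adic representation of the Galois group of a number field $K$, unramified almost everywhere and de Rham at $\ell$. We call $V$ \emph{effective} if all its Hodge--Tate weights are nonnegative, the cyclotomic character having Hodge--Tate weight $-1$. We say that $V$ \emph{occurs in degree $w$} if there is a smooth projective variety $Y$ over $K$ such that each irreducible constituent of $V$ is a subquotient of $H^w(Y_{\Qbar},\Ql)$. No Tate twist is allowed here.

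A representation which occurs in degree $w$ is effective, and pure of weight $w$. The converse is expected to hold. Fontaine and Mazur \cite{FM} conjecture that an irreducible $V$ appears in some $H^k(X_{\Qbar},\Ql)(t)$. Under the Tate conjecture it is then cut out by a motive, and if $V$ is effective, Grothendieck's general Hodge conjecture \cite{Grothendieck} says that this motive comes, by a Gysin map, from degree $k-2t$. We refer to this converse as the \emph{effective Fontaine--Mazur conjecture}. It remains a problem when $X$ is given, because one has to find a new variety.

For objects of CM-type the twist can be removed. This is due to Abdulali \cite{AbdulaliCM} in the setting of Hodge structures; see also Hazama \cite{Hazama}, and, for CM motives over number fields, Kahn and Otsubo \cite{KO}. The general Hodge conjecture for CM abelian varieties has recently been deduced from it in \cite{OpenAI}. There are similar results for some other abelian varieties \cite{AbdulaliIV}, and over finite fields \cite{MR}. For elliptic modular forms the Kuga--Sato variety already has the right dimension \cite{DeligneMF, Scholl}.

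Over larger fields the usual constructions do not give the right degree. The Galois representations of Hilbert modular forms \cite{Carayol, BR}, and of conjugate self-dual cusp forms on $GL_n$ \cite{HT, Shin, Caraiani}, are obtained, up to a Hecke character, from powers of the universal abelian scheme over a Shimura variety. The degree in which they are found grows with the \emph{sum} of the weights at the archimedean places. The conjecture asks for a degree determined by the \emph{largest} of these weights.

In this paper we prove the effective Fontaine--Mazur conjecture for these representations (Theorem \ref{main}). Let $\pi$ be a regular algebraic, polarizable, cuspidal automorphic representation of $GL_n$ over a totally real or CM field, and let $r(\pi)$ be its Galois representation. If $n$ is odd, or $\pi$ is square integrable at a finite place, then every effective twist of $r(\pi)$ by a de Rham character occurs in the degree equal to its weight. The same is true of tensor products of such representations, and of $r(\pi)^{\otimes 2}$ for arbitrary $\pi$. By potential automorphy the result extends to regular compatible systems (Theorem \ref{systems}). We deduce that the Tate conjecture implies the general Hodge conjecture for a class of motives which need not come from abelian varieties (Theorem \ref{hodge}).

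We do not treat $r(\pi)$ itself when $n$ is even and no finite component of $\pi$ is square integrable. That case includes the existence of an abelian variety for every Hilbert newform of parallel weight $2$, which as far as we know is still open (see \cite{Blasius}).

The proof keeps the Shimura variety and changes the abelian scheme. We break the coefficient system into factors, each of which involves at most one exterior power at each archimedean place. After a twist by a CM character, each factor comes from the first cohomology of an abelian scheme. Exterior powers in signature $(1,n-1)$ were used to construct abelian varieties by Satake \cite{Satake}, and were applied to Tate twists in \cite{AbdulaliIV}. Tensor products over the archimedean places go back to Mumford \cite{Mumford}, and CM twists are used by Deligne \cite{DeligneCorvallis} and van Geemen \cite{vanGeemen}. To reach every effective twist we extend the decomposition of an effective infinity type into CM-types given in \cite[Theorem 3]{AbdulaliCM}. Some restriction on the Shimura variety is needed for such an argument, in view of the example in \cite{AbdulaliIII}.

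\section{Galois representations}

Number fields are subfields of $\Qbar\subset\bC$. We write $\Gamma_K=\Gal(\Qbar/K)$, and $c$ for complex conjugation. A CM field is assumed to be imaginary. We fix a prime $\ell$ and an arbitrary isomorphism $\Ql\cong\bC$, and we identify these two fields. A de Rham representation $V$ of $\Gamma_K$ then has a multiset $\HT_\tau(V)$ of Hodge--Tate weights for each $\tau:K\to\bC$. It is effective if these are nonnegative for all $\tau$.

A \emph{variety} is a smooth projective scheme of pure dimension, not necessarily connected. We abbreviate $H^k(Y_{\Qbar},\Ql)$ to $H^k(Y)$. By the theorems of Deligne and Faltings, $H^k(Y)$ is pure of weight $k$ and de Rham, and its Hodge--Tate weights lie between $0$ and $\dim Y$.

\begin{lemma}\label{occurs}
Let $V$ be a semisimple representation of $\Gamma_K$, and let $K'$ be a finite extension of $K$. Then $V$ occurs in degree $w$ if and only if its restriction to $\Gamma_{K'}$ does. In that case the variety may be chosen of dimension $w$.
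\end{lemma}

\begin{proof}
One implication is obtained by extending scalars. For the other, let $Y$ be a variety over $K'$ which realizes the restriction. Let $V_0$ be an irreducible summand of $V$, and $V_1$ an irreducible quotient of its restriction to $\Gamma_{K'}$. Then $V_0$ embeds in $\Ind V_1$, which is a subquotient of $\Ind H^w(Y)$. The last representation is the cohomology of $Y$ regarded as a scheme over $K$.

If $\dim Y>w$, the weak Lefschetz theorem allows us to replace $Y$ by a smooth hyperplane section. If $\dim Y<w$, we multiply $Y$ by a projective space.
\end{proof}

We shall use the following standard facts about a de Rham character $\chi$ of $\Gamma_K$ (see \cite[\S 1]{TY}). Its Hodge--Tate weight $h_\tau(\chi)$ depends only on the restriction of $\tau$ to the largest subfield of $K$ which is CM or totally real. It is pure, of weight $h_\tau(\chi)+h_{c\tau}(\chi)$ for any $\tau$. If all the $h_\tau(\chi)$ are zero, it has finite order.

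Our reference for Shimura varieties is \cite{Milne}. A homomorphism $h$ from $\bC^\times$ defines Hodge types by the rule that $h(z)$ acts in type $(p,q)$ as $z^{-p}\bar z^{-q}$. For all the Shimura data $(G,\sD)$ below, the rational points of the center are discrete in its finite adelic points. Thus, for small $U\subset G(\bA_f)$, the tower of canonical models is a Galois covering with group $U$ of the model $S_U$ of level $U$. A representation $W$ of $G$ over $\Ql$ therefore defines a lisse sheaf $\sL_W$ on $S_U$. We normalize this construction so that the standard representation of the symplectic similitude group gives the Tate module of the universal abelian scheme. A morphism of Shimura data induces an equivariant morphism of towers, defined over the compositum of the reflex fields \cite[5.4]{DeligneTravaux}. The formation of $\sL_W$ commutes with pullback by such morphisms, and with tensor operations.

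Let $L$ be a CM field which is Galois over $\bQ$. Put $\Delta=\Gal(L/\bQ)$, and note that $c$ is central in $\Delta$. A \emph{type} is a function $\phi:\Delta\to\bZ$ for which $\phi(\gamma)+\phi(c\gamma)$ is independent of $\gamma$. It is a \emph{CM-type} if this sum is $1$ and $\phi\geq 0$. Let $T\subset\Res_{L/\bQ}\bG_m$ be the torus of elements $x$ with $x\bar x\in\bG_m$, and let $T^1$ be the subtorus on which $x\bar x=1$. A type defines $h_\phi:\bC^\times\to T(\bR)$ by
$$\gamma(h_\phi(z))=z^{-\phi(\gamma)}\bar z^{-\phi(c\gamma)}.$$

The Shimura variety of $(T,h_\phi)$ is finite at each level, and the inclusion $L\subset\bC$, viewed as a character of $T$, defines a sheaf of rank one on it. We denote by $\chi_\phi$ the Galois character given by a stalk of this sheaf. By the reciprocity law which defines the canonical model, the restriction of $\chi_\phi$ to a small open subgroup of $\Gamma_L$ does not depend on the level or on the point, and
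$$\chi_{\phi+\phi'}=\chi_\phi\chi_{\phi'}$$
on such a subgroup. We shall only be concerned with these restrictions.

\begin{lemma}\label{character}
The character $\chi_\phi$ is de Rham. If $\tau$ restricts to $\gamma\in\Delta$, then $h_\tau(\chi_\phi)=\phi(\gamma^{-1})$.
\end{lemma}

\begin{proof}
The CM-types generate the group of types, so we may assume that $\phi$ is a CM-type. Then $L$, with the Hodge structure $h_\phi$, is the first cohomology of an abelian variety $A$ with multiplication by $L$, defined over a number field $K\supset L$. By the theorem of Shimura and Taniyama, $\chi_\phi$ gives the Galois action on the line in $H^1(A)$ on which $L$ acts through its inclusion in $\bC$. The field $L$ acts on $H^0(A,\Omega^1)\otimes_{K,\tau}\bC$ through the embeddings $\gamma\gamma'$ with $\phi(\gamma')=1$. The inclusion is among these exactly when $\phi(\gamma^{-1})=1$. The lemma now follows from the de Rham comparison theorem.
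\end{proof}

\section{Abelian schemes}

By a \emph{unitary datum} of degree $n$ over a CM field $F'$ we mean a Shimura datum of PEL-type with the following properties. Its group consists of the unitary similitudes, with multiplier in $\bG_m$, of a central simple $F'$-algebra of degree $n$ with an involution of the second kind. The signature at each archimedean place of $F'$ is $(1,n-1)$ or $(0,n)$. The Shimura varieties are projective.

In this section $(G,\sD)$ is a finite product, possibly empty, of unitary data. Let $G^1\subset G$ be the product of the unitary groups, and $Z\subset G$ the split torus which is the product of the groups of scalars. Then $G=G^1Z$, and the weight homomorphism takes values in $Z$. For $h\in\sD$, the element $h(i)$ lies in $G^1(\bR)$ and defines a Cartan involution of $G^1$.

Choose the Galois CM field $L$ so that it contains the fields $F'$ and splits the algebras. This is possible because every central simple algebra over a number field is split by a cyclotomic extension. Then $G_L$ is a product of general linear groups, so each irreducible representation of $G_\bC$ is defined over $L$.

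Let $W$ be an irreducible representation of $G_L$. For $\gamma\in\Delta$, the space $W^\gamma=W\otimes_{L,\gamma}\bC$ is a representation of $G_\bC$. We write $\sL_W$ for the sheaf attached to $W^1$. An element $h\in\sD$ decomposes $W^\gamma$ into types $(p,q)$. The sum $k=p+q$ is the same for all types and all $\gamma$, since $Z$ acts on $W$ by a character defined over $\bQ$. Let $b_W(\gamma)$ be the least $p$ which appears in $W^\gamma$, and let $b_W(\gamma)+e_W(\gamma)$ be the greatest. These numbers do not depend on $h$. We call the function $e_W$ the \emph{width} of $W$. Complex conjugation carries the $(p,q)$ part of $W^\gamma$ to the $(q,p)$ part of $W^{c\gamma}$. Hence
\begin{equation}\label{symmetry}
e_W(c\gamma)=e_W(\gamma),\qquad b_W(\gamma)+b_W(c\gamma)+e_W(\gamma)=k.
\end{equation}

In the next two lemmas, $U$ is sufficiently small, and $S_U$ is considered over a sufficiently large number field.

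\begin{lemma}\label{rankone}
If $\dim W=1$, then $b_W$ is a type, and $\sL_W$ is the geometrically constant sheaf defined by $\chi_{b_W}$.
\end{lemma}

\begin{proof}
Since $e_W=0$, the first assertion follows from \eqref{symmetry}. The character $W$ defines a homomorphism $G\to\Res_{L/\bQ}\bG_m$ over $\bQ$. It maps $Z$ into $\bG_m$. It maps $G^1$ into $T^1$, because the abelianization of $G^1$ is compact over $\bR$. We therefore have a morphism of Shimura data $(G,\sD)\to(T,h_{b_W})$. The sheaf $\sL_W$ is the pullback of the sheaf whose stalks define $\chi_{b_W}$.
\end{proof}

\begin{lemma}\label{layer}
Let $q:\Delta\to\{0,1\}$ be a function such that
$$q(\gamma)+q(c\gamma)+e_W(\gamma)=1\qquad(\gamma\in\Delta).$$
Then $\phi=q-b_W$ is a type, and there is a polarized abelian scheme $f:A\to S_U$ such that $\sL_W\otimes\chi_\phi$ is a direct summand of $R^1f_*\Ql$.
\end{lemma}

\begin{proof}
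By \eqref{symmetry} we have $\phi(\gamma)+\phi(c\gamma)=1-k$, so $\phi$ is a type. Let $H$ be the rational vector space underlying $W$. It is a representation of $G\times T$ over $\bQ$, with $T$ acting through the $L$-structure. We have
$$H_\bC=\bigoplus_{\gamma\in\Delta}W^\gamma,$$
and $T$ acts on $W^\gamma$ by the character $\gamma$. For $h\in\sD$, the pair $(h,h_\phi)$ defines a Hodge structure on $H$ of weight $k+(1-k)=1$. The first Hodge index on $W^\gamma$ lies between $q(\gamma)$ and $q(\gamma)+e_W(\gamma)$, hence between $0$ and $1$. Thus $H$ has types $(1,0)$ and $(0,1)$.

We next find a polarization. The element $C=(h(i),h_\phi(i))$ defines a Cartan involution of $G^1\times T^1$, and its square is central. By \cite[Prop.~1.20]{Milne} there is a bilinear form $\psi$ on $H_\bR$, invariant under $G^1\times T^1$, for which $\psi(x,Cy)$ is symmetric and positive definite. It is alternating, since $C^2=-1$ on $H$. The space of invariant alternating forms is defined over $\bQ$. For any form in this space $\psi(x,Cy)$ is symmetric, and positivity is an open condition. So we may take $\psi$ to be rational. The group $G\times T$ is generated by $G^1\times T^1$ and $Z\times\bG_m$, and the latter acts on $H$ by scalars. Therefore $G\times T$ preserves $\psi$ up to a scalar.

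The dual representation $H^\vee$ now gives a morphism from the datum $(G\times T,\sD\times\{h_\phi\})$ to a Siegel datum. Choose levels $U$ and $U_T$ which map into a level at which the Siegel variety is a fine moduli space. Pull back the universal abelian scheme to the product of $S_U$ and the Shimura variety of $(T,h_\phi)$. Its first cohomology sheaf is the sheaf attached to $H$. Choose a point of the second factor, and let $A$ be the restriction of this abelian scheme to the corresponding copy of $S_U$. The summand $W^1$ of $H_\bC$ gives the summand $\sL_W\otimes\chi_\phi$ of $R^1f_*\Ql$.
\end{proof}

\begin{proposition}\label{schemes}
Let $W_0,\dots,W_N$ be irreducible representations of $G_L$, with $\dim W_0=1$ and $e_{W_i}\leq 1$ for all $i$. Let $\xi$ be an irreducible summand of their tensor product, and put $b=\sum_{i=0}^Nb_{W_i}$. Suppose that $q:\Delta\to\bZ_{\geq 0}$ satisfies
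\begin{equation}\label{budget}
q(\gamma)+q(c\gamma)+\sum_{i=1}^Ne_{W_i}(\gamma)=N\qquad(\gamma\in\Delta).
\end{equation}
Then $q-b$ is a type. For every $d$ and every small $U$, the representation
$$H^d(S_{U,\Qbar},\sL_\xi)\otimes\chi_{q-b}$$
occurs in degree $d+N$ over a sufficiently large number field.
\end{proposition}

\begin{proof}
Consider a pair $\{\gamma,c\gamma\}$. By \eqref{budget}, exactly $q(\gamma)+q(c\gamma)$ of the indices $1,\dots,N$ have $e_{W_i}(\gamma)=0$. Define $(q_i(\gamma),q_i(c\gamma))$ to be $(1,0)$ for $q(\gamma)$ of these indices, and $(0,1)$ for the other $q(c\gamma)$. For the indices with $e_{W_i}(\gamma)=1$, define it to be $(0,0)$. Doing this for each pair, we obtain functions $q_1,\dots,q_N$ with sum $q$, such that $q_i$ and $W_i$ satisfy the hypothesis of Lemma \ref{layer}. In particular $q-b$ is a sum of types.

We may shrink $U$, since pullback by a finite \'etale covering is injective on cohomology. Let $f_i:A_i\to S_U$ be the abelian schemes given by Lemma \ref{layer}, and let $f:A\to S_U$ be their fiber product; if $N=0$, let $A=S_U$. The total space $A$ is smooth and projective. By the K\"unneth formula, $R^Nf_*\Ql$ has the direct summand
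$$\bigotimes_{i=1}^N\left(\sL_{W_i}\otimes\chi_{q_i-b_{W_i}}\right)\cong\left(\bigotimes_{i=0}^N\sL_{W_i}\right)\otimes\chi_{q-b},$$
where we have used Lemma \ref{rankone} for $W_0$. Hence $\sL_\xi\otimes\chi_{q-b}$ is a direct summand of $R^Nf_*\Ql$.

Multiplication by $2$ on $A$ acts on $R^jf_*\Ql$ as $2^j$, so the Leray spectral sequence of $f$ degenerates. Thus $H^d(S_{U,\Qbar},R^Nf_*\Ql)$ is a subquotient of $H^{d+N}(A)$, and the proposition follows.
\end{proof}

\section{Automorphic representations}

Let $F$ be a CM field. Let $\pi$ be a cuspidal automorphic representation of $GL_n(\bA_F)$ which is regular algebraic and conjugate self-dual. Its weight is a family of integers
$$a_{\sigma,1}\geq\dots\geq a_{\sigma,n}\qquad(\sigma:F\to\bC),$$
with $a_{c\sigma,i}=-a_{\sigma,n+1-i}$. There is an associated semisimple representation $r(\pi)$ of $\Gamma_F$. It is de Rham and pure of weight $n-1$, it is compatible with the local Langlands correspondence at all places not dividing $\ell$, and
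\begin{equation}\label{weights}
\HT_\sigma(r(\pi))=\{a_{\sigma,i}+n-i:1\leq i\leq n\}.
\end{equation}
See \cite[\S 1]{BLGGT1} and \cite{Caraiani}. The integer
$$m_\pi(\sigma)=a_{\sigma,1}-a_{\sigma,n}$$
depends only on the archimedean place defined by $\sigma$. The highest weight $a_\sigma$ of $SL_n$ is a sum of $m_\pi(\sigma)$ fundamental weights, and so is the highest weight of the dual representation.

We call a pair $(\pi,\eps)$ \emph{admissible} if $n\geq 2$ and one of the following holds:
\begin{enumerate}
\item $\eps=1$, and $n$ is odd;
\item $\eps=1$, and $\pi$ is square integrable at some finite place;
\item $\eps=2$.
\end{enumerate}
The next proposition collects what we need from the work of Harris and Taylor, Shin, and Caraiani. For a unitary datum over $F'$, the derived group of $G_\bC$ is a product of copies of $SL_n$ indexed by the archimedean places of $F'$.

\begin{proposition}\label{known}
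Let $(\pi,\eps)$ be admissible. There exist CM fields $F\subset F^0\subset F'$ with $[F':F^0]=\eps$, a unitary datum $(G,\sD)$ of degree $n$ over $F'$, an irreducible representation $\xi$ of $G_\bC$, and a de Rham character $\theta$ of $\Gamma_{F'}$, with these properties.
\begin{enumerate}
\item[(a)] The signature is $(1,n-1)$ at the $\eps$ places of $F'$ lying over the place defined by the inclusion $F^0\subset\bC$, and $(0,n)$ elsewhere.
\item[(b)] On the factor $SL_n$ belonging to $\sigma:F'\to\bC$, either $\xi$ or its dual has highest weight $a_{\sigma|F}$.
\item[(c)] For small $U$, each constituent of $r(\pi)^{\otimes\eps}|_{\Gamma_{F'}}\otimes\theta$ is a subquotient of $H^{\eps(n-1)}(S_{U,\Qbar},\sL_\xi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case one makes a solvable base change of $\pi^\vee$, and descends it, together with a Hecke character of an imaginary quadratic field, to $G$. This Hecke character gives $\theta$. The embedding at which the signature is indefinite may be prescribed.

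For odd $n$, the cohomology is computed in \cite[Corollaries 6.5 and 6.8]{Shin}, and the auxiliary field and character are chosen in \cite[\S 7]{Shin}. The result is restated in the form used here in \cite[\S 3.1]{BLGGT1}. The square integrable case is in the proof of \cite[Theorem VII.1.9]{HT}, and is restated in \cite[\S 2]{TY}. The case $\eps=2$ is in \cite[\S\S 2 and 7]{Caraiani}. These authors work with moduli schemes, which are finite disjoint unions of copies of $S_U$ \cite[\S 8]{Kottwitz}.
\end{proof}

\begin{theorem}\label{main}
Let $(\pi_1,\eps_1),\dots,(\pi_s,\eps_s)$ be admissible pairs over a CM field $F$, where $s\geq 0$. Let $V$ be a representation of $\Gamma_K$ whose restriction to some open subgroup is isomorphic to
$$r(\pi_1)^{\otimes\eps_1}\otimes\dots\otimes r(\pi_s)^{\otimes\eps_s}\otimes\chi,$$
with $\chi$ a de Rham character of that subgroup. Let $w$ be the weight of $V$. If $V$ is effective, then it occurs in $H^w(Y)$ for a smooth projective variety $Y$ over $K$ of dimension $w$.
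\end{theorem}

\begin{proof}
The representation $V$ is semisimple, because its restriction to an open subgroup is a tensor product of semisimple representations. By Lemma \ref{occurs} we may enlarge $K$ as often as we wish. Let $\pi_j$ be a representation of $GL_{n_j}$, and put
$$R=\bigotimes_jr(\pi_j)^{\otimes\eps_j},\qquad d=\sum_j\eps_j(n_j-1),\qquad m=\sum_j\eps_jm_{\pi_j}.$$
Let $N=w-d$.

Apply Prop.~\ref{known} to each pair. This gives fields $F^0_j\subset F'_j$, data $(G_j,\sD_j)$, representations $\xi_j$, and characters $\theta_j$. Let $(G,\sD)$, $\xi$ and $\theta$ be their products. By the K\"unneth formula, the constituents of $R\otimes\theta$ are subquotients of $H^d(S_{U,\Qbar},\sL_\xi)$. Choose $L$ as in the previous section, and so large that it contains $F$ and that $h_\tau(\chi)$ depends only on $\tau|_L$. We regard functions of the embeddings of $F$ as functions on $\Delta$.

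We first describe the effective twists of $R$ of weight $w$. The representation $R$ has weight $d$. If $p_0(\gamma)$ is its least Hodge--Tate weight at $\gamma$, then \eqref{weights} shows that
$$p_0(\gamma)+p_0(c\gamma)=-m(\gamma).$$
Let $\eta$ be a de Rham character of weight $N$ whose Hodge--Tate weights factor through $\Delta$. The least Hodge--Tate weight of $R\otimes\eta$ at $\gamma$ is
$$p_\eta(\gamma)=p_0(\gamma)+h_\gamma(\eta).$$
Thus $R\otimes\eta$ is effective if and only if $p_\eta$ belongs to the finite set
$$P=\{p:\Delta\to\bZ_{\geq 0}\mid p(\gamma)+p(c\gamma)+m(\gamma)=N\text{ for all }\gamma\}.$$
By hypothesis $p_\chi\in P$. In particular, $0\leq m\leq N$.

Next we break up $\xi$. The simple factors of the derived group of $G_L$ are indexed by pairs $(j,v)$, with $v$ an archimedean place of $F'_j$. For each archimedean place $u$ of $F$, choose disjoint subsets $I_{1,u},\dots,I_{s,u}$ of $\{1,\dots,N\}$ with
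$$|I_{j,u}|=\eps_jm_{\pi_j}(u).$$
This can be done because $m(u)\leq N$. Let $v^0$ be a place of $F^0_j$ over $u$. By Prop.~\ref{known}(b), the highest weight of $\xi$ on the product of the factors $(j,v)$ with $v\mid v^0$ is a sum of $\eps_jm_{\pi_j}(u)$ fundamental weights. Label these fundamental weights by the elements of $I_{j,u}$, using each label once. Do this for all $j$ and all $v^0$. For $1\leq i\leq N$, let $W_i$ be an irreducible representation of $G_L$ whose highest weight on the derived group is the sum of all the fundamental weights with label $i$. The highest constituent of $W_1\otimes\dots\otimes W_N$ agrees with $\xi$ on the derived group. Hence there is a character $W_0$ of $G_L$ such that $\xi$ is a summand of $W_0\otimes\dots\otimes W_N$.

We compute the width of $W_i$. The center acts on $W_i^\gamma$ by scalars, so only the projection of $h$ to the adjoint group matters. This projection is trivial on the factors of signature $(0,n_j)$. On a factor of signature $(1,n_j-1)$, the Hodge cocharacter is conjugate, modulo the center, to $z\mapsto\operatorname{diag}(z^{\pm1},1,\dots,1)$. On any fundamental representation, that is, on any exterior power of degree between $1$ and $n_j-1$, this cocharacter has exactly two weights, and they differ by $1$. Therefore $e_{W_i}(\gamma)$ is the number of noncompact factors which act nontrivially on $W_i^\gamma$.

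The factor $(j,v)$ acts nontrivially on $W_i^\gamma$ if and only if $(j,\gamma^{-1}v)$ acts nontrivially on $W_i$. By Prop.~\ref{known}(a), as $v$ runs over the noncompact places of $F'_j$, the places $\gamma^{-1}v$ are those which lie over the place of $F^0_j$ defined by $\gamma^{-1}$. For every $j$, this place lies over the same place $u$ of $F$, namely the one defined by $\gamma^{-1}$. So $e_{W_i}(\gamma)$ is the number of $j$ with $i\in I_{j,u}$. Since the sets $I_{j,u}$ are disjoint, we get
$$e_{W_i}(\gamma)\leq 1,\qquad\sum_{i=1}^Ne_{W_i}(\gamma)=m(\gamma^{-1}).$$

Now let $p$ be any element of $P$, and put $q(\gamma)=p(\gamma^{-1})$. As $c$ is central, $q$ satisfies \eqref{budget}. Let $b$ be as in Prop.~\ref{schemes}, and set
$$\eta(p)=\theta\,\chi_{q-b}.$$
That proposition shows that $R\otimes\eta(p)$ occurs in degree $d+N=w$ over some number field. It is therefore effective of weight $w$, so $p_{\eta(p)}\in P$. By Lemma \ref{character},
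$$p_{\eta(p)}=p+\delta,\qquad\text{where}\quad\delta(\gamma)=p_0(\gamma)+h_\gamma(\theta)-b(\gamma^{-1}).$$
The function $\delta$ does not depend on $p$. Translation by $\delta$ thus maps the nonempty finite set $P$ into itself, which forces $\delta=0$.

Finally take $p=p_\chi$. Then $\eta(p)$ and $\chi$ have the same Hodge--Tate weights, so they agree on an open subgroup. Hence $V$ is isomorphic to $R\otimes\eta(p)$ on an open subgroup, and Lemma \ref{occurs} completes the proof.
\end{proof}

The dimension in Theorem \ref{main} is the best possible. In the notation of the proof, the greatest Hodge--Tate weight of $V$ at $c\gamma$ is $p_\chi(c\gamma)+d+m(\gamma)=w-p_\chi(\gamma)$. If we normalize $V$ by a Tate twist so that its least Hodge--Tate weight is $0$, then its greatest is $w$. No Tate twist of $V$ can then appear in the cohomology of a variety of dimension less than $w$.

The theorem also applies to regular algebraic cuspidal representations, over a totally real or CM field, which are polarizable in the sense of \cite[\S 2.1]{BLGGT2}. If the field is totally real, we first adjoin an imaginary quadratic field. We can choose it so that the base changes remain cuspidal \cite[Ch.~3, Theorem 4.2]{AC}, and so that finitely many given primes split in it. Over a CM field, a twist by an algebraic Hecke character makes a polarizable representation conjugate self-dual \cite[Lemma 4.1.4]{CHT}. These operations preserve square integrability at the given primes. They change the Galois representation only by restriction and by a de Rham character.

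For weakly compatible systems we use the terminology of \cite[\S 5.1]{BLGGT2} and \cite{PT}. Such a system is \emph{regular} if its Hodge--Tate weights at each embedding are distinct. Over a totally real field, it is \emph{totally odd and polarized} if it is symplectic with totally odd multiplier, or orthogonal with totally even multiplier, the multipliers forming a compatible system. We say that an $n$-dimensional $\ell$-adic representation has \emph{maximal monodromy} at a place $v\nmid\ell$ if the $(n-1)$-st power of its monodromy operator at $v$ is nonzero.

\begin{theorem}\label{systems}
Let $\{r_\lambda\}$ be a pure, regular, totally odd, polarized, weakly compatible system of rank $n$ over a totally real or CM field $F$. Assume that some member is absolutely irreducible. Let $V$ be any member, and let $\chi$ be a de Rham character of an open subgroup of $\Gamma_F$.
\begin{enumerate}
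\item[(a)] Suppose that $n$ is odd, or that some member has maximal monodromy at some place. If $V\otimes\chi$ is effective of weight $w$, then it occurs in degree $w$.
\item[(b)] If $V^{\otimes2}\otimes\chi$ is effective of weight $w$, then it occurs in degree $w$.
\end{enumerate}
\end{theorem}

\begin{proof}
If $n=1$, this is Theorem \ref{main} with $s=0$. Let $n\geq2$. By the theorem of Patrikis and Taylor \cite[Theorem 2.1]{PT}, the system is a direct sum of compatible systems over $F$, each of which comes, over a finite totally real or CM extension, from a regular algebraic, polarizable, cuspidal representation. By irreducibility there is only one summand. The preceding remarks now give a conjugate self-dual $\pi$ over a CM field with the following property: each $r_\lambda$ is, on an open subgroup, a twist of $r(\pi)$ by a de Rham character, for a suitable identification of its coefficient field with $\bC$.

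Maximal monodromy is preserved by restriction and twisting. If it holds for one member, local-global compatibility \cite{Caraiani} shows that $\pi$ is a twist of the Steinberg representation at some finite place. Thus $(\pi,1)$ is admissible in case (a). The pair $(\pi,2)$ is always admissible. Both assertions follow from Theorem \ref{main}.
\end{proof}

We turn to coniveau. By the Tate conjecture for a variety over $K$ we mean that its $\ell$-adic cohomology is semisimple, and that its Tate classes are spanned by the classes of algebraic cycles. The following argument is the usual one, going back to \cite{Grothendieck}.

\begin{proposition}\label{coniveau}
Let $X$ be a variety over $K$, and let $V\subset H^k(X)$ be a semisimple subrepresentation. Suppose that $V(t)$ occurs in $H^w(Y)$, where $w=k-2t=\dim Y$. If the Tate conjecture holds for $Y$ and $Y\times X$, then $V$ vanishes on the complement of a closed subset of $X$ of codimension at least $t$.
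\end{proposition}

\begin{proof}
Since $H^w(Y)$ is semisimple, each irreducible summand of $V$ is the image of an equivariant map $H^w(Y)(-t)\to H^k(X)$. By Poincar\'e duality such a map is an invariant element of
$$H^w(Y)\otimes H^k(X)(w+t)\subset H^{2(w+t)}(Y\times X)(w+t).$$
It is therefore a linear combination of classes of cycles of codimension $w+t$. These cycles have dimension $\dim X-t$. The union of their projections to $X$ is a closed subset of codimension at least $t$, and the image of the map vanishes on its complement.
\end{proof}

\begin{theorem}\label{hodge}
Let $X$ be a smooth projective variety over $\bQ$. Let $M\subset H^k(X(\bC),\bQ)$ be the image of an idempotent induced by an algebraic correspondence over $\bQ$. Assume that the Hodge numbers of $M$ are at most $1$, and that $M_\ell=M\otimes\Ql$ is irreducible for some $\ell$. Assume also that $\dim M$ is odd, or that $M_\ell$ has maximal monodromy at some prime.

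If $M^{p,q}=0$ for $p<t$, then $M_\ell(t)$ occurs in $H^{k-2t}(Y)$ for a variety $Y$ over $\bQ$ of dimension $k-2t$. The Tate conjecture for $Y$ and $Y\times X$ implies that $M$ is supported in codimension $t$, as the general Hodge conjecture predicts.
\end{theorem}

\begin{proof}
Consider the semisimplifications of the realizations of $M$ at all primes. They form a weakly compatible system, by \cite[Theorem 2]{KM} and the comparison theorems of $p$-adic Hodge theory. The system is pure of weight $k$. Its Hodge--Tate weights are the integers $p$ with $M^{p,k-p}\neq0$, each with multiplicity one.

An ample class defined over $\bQ$ gives, through the Lefschetz decomposition, a polarization of $H^k(X(\bC),\bQ)$. This form is $(-1)^k$-symmetric, and its $\ell$-adic realizations are Galois equivariant with values in $\bQ_\ell(-k)$. It is nondegenerate on the Hodge substructure $M$. Hence the realizations of $M$, and with them their semisimplifications, are orthogonal with even multiplier when $k$ is even, and symplectic with odd multiplier when $k$ is odd.

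Thus Theorem \ref{systems}(a) applies to the effective representation $M_\ell(t)$, and Lemma \ref{occurs} gives $Y$. The last assertion follows from Prop.~\ref{coniveau} and the comparison of \'etale and singular cohomology for open subsets of $X$.
\end{proof}

\section{Examples}

We write out Theorem \ref{main} in some familiar cases. None of them depends on a conjecture.

\begin{example}
For $s=0$ the theorem says that an effective algebraic Hecke character of weight $w$ occurs in degree $w$. The Shimura variety is a point, and the variety of Prop.~\ref{schemes} is a product of $w$ abelian varieties of CM-type. This is the $\ell$-adic form of \cite[Theorem 3]{AbdulaliCM}.
\end{example}

\begin{example}\label{hilbert}
Let $f$ be a Hilbert newform over a totally real field, with weights $k_\sigma\geq2$ of the same parity. Suppose that $f$ is square integrable at a finite place, and put $k_0=\max k_\sigma$. The representation $\rho_f$ has weight $k_0-1$, and its Hodge--Tate weights at $\sigma$ are
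$$\frac{k_0-k_\sigma}{2},\qquad\frac{k_0+k_\sigma}{2}-1.$$
So $\rho_f$ occurs in the middle cohomology of a variety of dimension $k_0-1$. The realization in a power of the universal abelian scheme over a Shimura curve has degree at least $1+\sum_\sigma(k_\sigma-2)$. In particular, such a form of parallel weight $3$ is realized in $H^2$ of a surface, and one of parallel weight $4$ in $H^3$ of a threefold, whatever the degree of the field.
\end{example}

\begin{example}
Let $f$ and $g$ be forms as in Example \ref{hilbert} over a real quadratic field, of weights $(2,k)$ and $(k,2)$, with $k\geq4$ even. Each of $\rho_f$ and $\rho_g$ needs a variety of dimension $k-1$. However,
$$(\rho_f\otimes\rho_g)\left(\tfrac{k-2}{2}\right)$$
has Hodge--Tate weights $0,1,k-1,k$ at both places. It therefore occurs in a variety of dimension $k$, instead of $2k-2$. Thus the theorem for tensor products says more than its special cases for the factors.
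\end{example}

\begin{example}
Let $\pi$ be a self-dual, regular algebraic, cuspidal representation of $GL_{2g+1}(\bA_\bQ)$, of any level. Let $V$ be its Galois representation, normalized to have weight $0$, and let $h$ be the greatest Hodge--Tate weight of $V$. Then $V(-h)$ occurs in the middle cohomology of a variety over $\bQ$ of dimension $2h$. If $\pi$ is the standard transfer of a Siegel eigenform of genus $g$ and weight $k>g$, the Hodge--Tate weights of $V$ are $0,\pm(k-1),\dots,\pm(k-g)$. The dimension is then $2k-2$, independently of the genus.
\end{example}

\end{document}
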